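\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kf}{\mathfrak{f}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf{1}}

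\title{The least character nonresidue over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a global function field $k$, and let $K/k$ be a nontrivial abelian extension whose conductor has degree $n$. Weil's Riemann hypothesis supplies an unramified prime of norm $O(n^2)$ that does not split completely in $K$. We prove that there is one of norm at most $n^{1+o(1)}$. The exponent $1$ is best possible, and nothing is assumed about the characteristic, the degree of $K/k$, or the ramification. In particular, every nonprincipal Dirichlet character modulo $Q\in\F_q[t]$ has a nonresidue of norm at most $(\log|Q|)^{1+o(1)}$. This is the function field form of the conjectured improvement to Ankeny's bound. The proof rests on cohomological vanishing theorems on a high power of the underlying curve.
\end{abstract}

\maketitle

\section{Introduction}

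Let $Q$ be a nonzero polynomial of degree at most $n$ over $\F_q$, and let $\chi$ be a nonprincipal Dirichlet character modulo $Q$. A monic irreducible polynomial $P$ is a \emph{nonresidue} for $\chi$ if $\chi(P)\notin\{0,1\}$. Its norm is $|P|=q^{\deg P}$. Weil's Riemann hypothesis gives
\begin{equation}\label{eqn:weil}
\sum_{\deg P=d}\chi(P)\ll \frac{nq^{d/2}}{d},
\end{equation}
and hence a nonresidue with $|P|\ll_q n^2$. This is the counterpart of Ankeny's bound $O((\log p)^2)$ for the least quadratic nonresidue modulo a prime $p$. In both settings the true exponent is expected to be $1$ rather than $2$. The difficulty is that \eqref{eqn:weil} says nothing about primes whose norm lies between $n$ and $n^2$.

We prove that the expected exponent holds over function fields. Throughout the paper $n\geq16$, and
\[
R(n):=(\log n)^{2/3}(\log\log n)^{1/3}.
\]

\begin{theorem}\label{thm:dirichlet}
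Let $Q\in\F_q[t]$ be nonzero of degree at most $n$. Every nonprincipal Dirichlet character modulo $Q$ has a nonresidue $P$ with
\[
\deg P\leq\log_q n+O(R(n)).
\]
The implied constant is absolute and effectively computable. In particular, $|P|\leq n^{1+o(1)}$ for fixed $q$.
\end{theorem}

This is a case of a bound in the Chebotarev density theorem. Let $k$ be a global function field of genus $g$ with constant field $\F_q$. A \emph{modulus} is an effective divisor of $k$.

\begin{theorem}\label{thm:abelian}
Let $K/k$ be a finite abelian extension whose conductor divides a modulus $\km$ of degree at most $n$. Let $S$ be a coset of a proper subgroup of $\Gal(K/k)$. Then there is a prime $\kp\nmid\km$ of $k$ with $\Frob_\kp\notin S$ and
\[
\deg\kp\leq\log_q n+O\big(R(n)+(\log n)^{1/3}\log(g+1)\big).
\]
The implied constant is absolute and effectively computable.
\end{theorem}

Taking $S=\{1\}$ bounds the least non-split prime. For a quadratic extension, the theorem bounds both the least inert prime and the least split prime. Slightly further out, we obtain a positive proportion of all primes.

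\begin{theorem}\label{thm:proportion}
For every $\epsilon>0$ there are constants $c=c(q,\epsilon)>0$ and $d_0=d_0(q,g,\epsilon)$ with the following property. In the setting of Theorem~\ref{thm:abelian}, if $d\geq d_0$ and $q^d\geq n^{1+\epsilon}$, then at least $cq^d/d$ primes $\kp\nmid\km$ of degree at most $d$ satisfy $\Frob_\kp\notin S$.
\end{theorem}

\section{History and discussion of results}

\subsection{Exponents for the least prime}

Let $K/k$ be a Galois extension of number fields. Cho, Lemke Oliver, and Zaman \cite{CLZ} bound the least prime whose Frobenius lies in a given rational class by $|\mathrm{Disc}(K)|^{\alpha+\epsilon}$, with $\alpha$ explicit and often very small. Their model is Vinogradov's work on the least quadratic nonresidue. Their benchmark is the bound $O((\log|\mathrm{Disc}(K)|)^2)$, which Ankeny \cite{Ankeny} and Lagarias--Odlyzko \cite{LO} derived from the Riemann hypothesis. Proofs of the extended Riemann hypothesis appeared in preprints late in 2026; see \cite{OpenAI,Liu}. We make no use of them. Granting them, $\alpha=0$ is admissible, and the remaining question is the correct power of the logarithm.

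For a fixed group and base field, that power is expected to be $1$. For a quadratic character of conductor $p$, the probabilistic model suggests a least nonresidue of size $O(\log p\log\log p)$; see \cite{BH,SV}. Montgomery \cite{Montgomery} deduced from the Riemann hypothesis that this order is attained. Kandhil, Languasco, and Moree \cite{KLM} improve on Ankeny's bound by assuming a pair correlation hypothesis as well.

Over function fields, the degree of the conductor takes the place of its logarithm, and the Riemann hypothesis has been available since Weil. The resulting bound $2\log_qn+O(1)$ and its relatives appear in the work of Shoup \cite{Shoup}, Murty--Scherk \cite{MS}, Wan \cite{Wan}, Hsu \cite{Hsu}, and Bhowmick--L\^e \cite{BL}. Elementary proofs of Weil's estimate, such as \cite{Bombieri,Kopparty}, stop at the same threshold. The closest work we know of that passes it is by Gorodetsky and Kovaleva \cite{GK}. They exploit a Frobenius symmetry of one explicit family of characters modulo powers of $t$ to obtain cancellation beyond the range given by the Riemann hypothesis. We know of no published exponent below $2$ valid for all characters, or for all quadratic characters.

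\subsection{Our approach}

Let $X\to C$ be a cyclic cover of curves of prime degree, and write $F$ for the Frobenius endomorphism. Suppose that every unramified point of $C(\F_{q^e})$ splits. Write $e=a_1+\dots+a_r$ with nearly equal parts. Then $C(\F_{q^e})$ is the intersection in $C^r$ of the $r$ hypersurfaces
\[
u_{i+1}=F^{a_i}u_i\qquad(i\in\Z/r\Z).
\]
At a point $y\in X^r$ above the $i$-th hypersurface, $F^{a_i}y_i$ and $y_{i+1}$ differ by an element $\sigma_i$ of the Galois group. The splitting hypothesis says that $\sum_i\sigma_i=0$ above the full intersection. We read this relation as a \v{C}ech cocycle of degree $r-1$, in which each $\sigma_i$ is placed on a curve cut out by $r-1$ of the hypersurfaces.

The hypersurfaces add up to an ample divisor, so a theorem of Lefschetz type should make this cocycle a coboundary. Ramification is the obstacle. However, $\sigma_i$ is needed only near a curve, and this lets us confine the obstacle to about $rn$ fibres of coordinate projections. These fit inside a hypersurface $W$ of degree about $n^{1/(r-1)}$. Ampleness survives the removal of $W$ provided that this degree is well below $q^{e/r}$, that is, when $q^e$ is well above $n^{r/(r-1)}$. For $r=2$ this is Weil's range, and the exponent tends to $1$ as $r$ grows.

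A single value of $e$ cannot give a contradiction. Indeed, if $q$ is odd and $e$ is even, then every unramified point of $\F_{q^e}$ splits in the cover $y^2=t^{q^{e/2}}+t$. We therefore use $r$ consecutive values of $e$. Applying Frobenius to individual coordinates changes the $a_i$, and the vanishing of cohomology allows us to chain together the coboundaries belonging to neighbouring choices. The conclusion is that almost all points over a very large field split, which is false.

Several classical ideas enter. Graphs of Frobenius and positivity on $C\times C$ underlie the geometric proof of Weil's theorem \cite{Grothendieck}. Auxiliary functions were brought to point counting by Stepanov and Bombieri \cite{Bombieri}, and the gain from many variables is Roth's \cite{Roth}. Our use of partial Frobenius maps is suggested by Drinfeld's lemma \cite{Drinfeld}. The role of $W$ is suggested by the relation between the topology of a nodal hypersurface and the forms of low degree through its nodes \cite{Dimca}.

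\subsection{Results for general abelian groups}

The theorems of the introduction all follow from one explicit statement.

\begin{theorem}\label{thm:explicit}
In the setting of Theorem~\ref{thm:abelian}, let $r\geq3$ and $a$ be integers with
\begin{equation}\label{eqn:hyp}
q^a\geq(4qr)^{3r}\max\big\{(g+1)^2,\;n^{1/(r-1)}\big\}.
\end{equation}
Then for some $e$ with $ra\leq e<ra+r$, at least $(4qr)^{-r^2}q^{ra}/e$ primes $\kp\nmid\km$ of degree $e$ satisfy $\Frob_\kp\notin S$.
\end{theorem}

The main term $\log_qn$ in Theorem~\ref{thm:abelian} cannot be lowered.

\begin{proposition}\label{prop:sharp}
For every $q$ and $d\geq1$, there is a quadratic extension of $\F_q(t)$, with conductor of degree at most $2q^d+1$, in which every unramified prime of degree at most $d$ splits.
\end{proposition}

Theorem~\ref{thm:abelian} also bounds the least non-split prime in any Galois extension whose group has nontrivial abelianization: apply it to the maximal abelian subextension, with $\km$ the relative discriminant. Our method does not treat perfect groups, and it does not in general produce a prescribed conjugacy class. It also relies on the Frobenius endomorphism, so it gives no new bound over number fields.

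\subsection{Some explicit consequences}

\begin{corollary}\label{cor:examples}
There is an absolute constant $c_0$ for which the following hold with $d=\log_qn+c_0R(n)$.
\begin{enumerate}[(a)]
\item If $Q\in\F_q[t]$ is nonzero of degree at most $n$, then $(\F_q[t]/Q)^\times$ is generated by the monic irreducibles of degree at most $d$ that are coprime to $Q$.
\item Let $q$ be odd, and let $f\in\F_q[t][x]$ be monic in $x$, with discriminant a nonsquare of degree at most $n$. Among the primes $P$ of degree at most $d$ not dividing the discriminant, there is one for which the factorization type of $f \bmod P$ is an even cycle type, and one for which it is odd.
\item Every hyperelliptic curve over $\F_q$ of genus at most $n$ has a closed point of degree at most $d$.
\end{enumerate}
\end{corollary}

For fixed $q$, part (a) gives an explicit generating set of size $n^{1+o(1)}$ for $\F_{q^n}^\times$ in any polynomial presentation of the field. Weil's bound gives size $n^{2+o(1)}$.

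\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the geometric tools. Section~\ref{sec:approach} states our general theorem and reduces it to the construction of a system of cocycles. Section~\ref{sec:cocycle} carries out that construction, first for tame covers and then for wild ones. Section~\ref{sec:proofs} deduces the results stated above.

\section{Preliminaries}\label{sec:prelim}

Let $p$ be the characteristic of $\F_q$, and let $C$ be the smooth projective curve with function field $k$. Schemes and morphisms are defined over $\F_q$ unless we say otherwise. We write $F$ for the $q$-power Frobenius endomorphism of such a scheme, and for its base changes. Effective divisors are identified with closed subschemes.

\subsection{Distances}

Let $\Omega$ be the completion of an algebraic closure of $\F_q((t))$. For a scheme $Y$ of finite type, let $Y^\an$ be the Berkovich space of $Y_\Omega$. If $Y$ is projective, a point $y$ with values in a complete extension of $\Omega$ has a reduction $\bar y$. For a closed subscheme $B\subseteq Y$, put
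\[
|B|(y):=\max_\nu|f_\nu(y)|,
\]
where the $f_\nu$ generate the ideal of $B$ near $\bar y$. This is a continuous function $Y^\an\to[0,1]$. It vanishes exactly on $B^\an$, and it is less than $1$ exactly when $\bar y\in B$. The following rules are immediate:
\[
|B\cap B'|=\max\{|B|,|B'|\},\qquad|\psi^{-1}B|=|B|\circ\psi,\qquad|B|\circ F=|B|^q.
\]
If $B\subseteq B'$ near $\bar y$, then $|B'|(y)\leq|B|(y)$. For effective divisors we have $|B+B'|=|B|\,|B'|$.

\subsection{Cyclic covers}\label{subsec:cyclic}

Let $K/k$ be cyclic of prime degree $\ell$, with group $\Lambda=\Z/\ell\Z$, and let $\pi\colon X\to C$ be the corresponding map of smooth projective curves. We allow constant field extensions, so $X$ need not be geometrically connected. Suppose that the conductor $\kf$ divides a modulus $\km$. For $z\in C(\F_{q^e})$ outside $\km$, define $\Fr_e(z)\in\Lambda$ by
\[
F^ex=\Fr_e(z)\,x\qquad\text{for }x\in\pi^{-1}(z).
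\]
If $z$ lies over a prime $\kp$ of degree exactly $e$, then $\Fr_e(z)=\Frob_\kp$.

All nonzero elements of $\Lambda$ have the same fixed scheme $\kr\subset X$. The different of $\pi$ is $(\ell-1)\kr$, so the conductor--discriminant formula gives $\pi_*\kr=\kf$, and hence $\pi^*\kf=\ell\kr$. Write $\Delta_C$ and $\Delta_X$ for the diagonals, and put $\dist(y,y')=|\Delta_X|(y,y')$. This is a $\Lambda$-invariant ultrametric.

\begin{lemma}\label{lem:twist}
Let $\mathcal G\subset(X\times X)^\an$ be the open set on which
\[
|\Delta_C|(\pi y,\pi y')<|\km|(\pi y').
\]
For $(y,y')\in\mathcal G$ there is a unique $\sigma=\sigma(y,y')\in\Lambda$ with $\dist(y,\sigma y')<|\kr|(y')$. The function $\sigma$ is locally constant, and $\mathcal G$ and $\sigma$ are invariant under $F\times F$.
\end{lemma}

\begin{proof}
The pullback of $\Delta_C$ is the sum of the graphs of the elements of $\Lambda$. On $\mathcal G$ we therefore have
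\[
\prod_{\sigma\in\Lambda}\dist(y,\sigma y')<|\km|(\pi y')\leq|\kf|(\pi y')=|\kr|(y')^\ell,
\]
which gives existence. If $\sigma\neq\sigma'$, then $\dist(\sigma y',\sigma'y')=|\kr|(y')$, so uniqueness follows from the ultrametric inequality. The $\ell$ conditions are open and partition $\mathcal G$. Finally, $F\times F$ raises both sides of each inequality to the power $q$.
\end{proof}

\subsection{Graphs of Frobenius}

Let $r\geq3$ and $[r]=\{1,\dots,r\}$. Indices of coordinates are read modulo $r$. The next lemma uses a standard nef class on $C\times C$; compare \cite{Mumford,Vojta}.

\begin{lemma}\label{lem:ample}
Let $\Gamma_i\subset C^r$ be the divisor $u_{i+1}=F^{a_i}u_i$, where $a_i\geq a$. Let $W$ be a divisor whose line bundle is an exterior tensor product of line bundles of degree at most $w$, where $w+2g^2<q^a/2$. Then for every nonempty $J\subseteq[r]$, the divisor $\sum_{i\in J}\Gamma_i-W$ is ample relative to the projection $C^r\to C^{[r]\setminus J}$.
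\end{lemma}

\begin{proof}
We may work over $\overline\F_q$. Write $H_i$ for the numerical class of a fibre of the $i$-th projection. We claim that $\Delta_C-\frac12H_1+2g^2H_2$ is nef on $C\times C$. For $g=0$ this holds because $\Delta_C\equiv H_1+H_2$. For $g\geq1$, embed $C$ in its Jacobian. The pullback of the theta divisor under $(u,u')\mapsto u-\lambda u'$ is nef, and its numerical class is
\[
gH_1+g\lambda^2H_2+\lambda(\Delta_C-H_1-H_2).
\]
Taking $\lambda=2g$ proves the claim.

Pulling back by $F^{a_i}\times1$ shows that $\Gamma_i-\frac12q^{a_i}H_i+2g^2H_{i+1}$ is nef on $C^r$. On each fibre of the projection, our divisor is thus a nef class plus $\sum_{i\in J}c_iH_i$, where $c_i\geq q^a/2-2g^2-w>0$. So it is ample on every fibre.
\end{proof}

\subsection{Two vanishing theorems}

We use \'etale cohomology with coefficients in $\Lambda$ only when $\ell\neq p$. Besides Verdier duality, we need two published results.
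\begin{itemize}
\item \emph{Artin's theorem} \cite[Exp.~XIV, Cor.~3.2]{SGA4}: on an affine scheme of finite type and dimension $r$ over $\Omega$, a torsion sheaf has no cohomology above degree $r$.
\item \emph{Berkovich's comparison theorems} \cite[\S7.1 and \S7.5]{Berkovich}: for constructible sheaves of $\Lambda$-vector spaces on separated schemes of finite type over $\Omega$, analytification preserves cohomology with compact support and commutes with higher direct images.
\end{itemize}

\begin{lemma}\label{lem:vanishing}
Let $f\colon Y\to P$ be a morphism of smooth projective schemes of pure dimensions $r$ and $r-s$. Let $\Sigma$ and $W$ be effective divisors on $Y$ such that $\Sigma-W$ is $f$-ample, and let $j<s$.
\begin{enumerate}[(a)]
\item Suppose that $\ell\neq p$. Put $V=(Y\setminus W)^\an$, and let $\Theta_R\subseteq V$ be the closed set on which $|W|\leq R\,|\Sigma|$. Then
\[
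\varinjlim_{R\to\infty}H^j_{\Theta_R}(V,\Lambda)=0.
\]
\item We have $H^j(Y,\cO(N(W-\Sigma)))=0$ for all sufficiently large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal N=\cO(\Sigma-W)$ and $U=Y\setminus(\Sigma\cup W)$.

(a) Choose $N\geq1$ and a line bundle $\mathcal A$ on $P$ such that $\mathcal N^N\otimes f^*\mathcal A$ is very ample, and choose a basis of its sections. The canonical rational section of $\mathcal N$ trivializes $\mathcal N$ on $U$. Dividing the basis by the $N$-th power of this section gives a morphism
\[
\phi\colon U\to\mathbb E,
\]
where $\mathbb E$ is the total space over $P$ of a direct sum of copies of $\mathcal A$. By very ampleness, $\phi$ is quasi-finite.

Give each line bundle the norm for which a local generator at $\bar y$ has norm $1$ at $y$, and give $\mathbb E^\an$ the maximum norm. The canonical section has norm $|\Sigma|/|W|$, and the largest norm of a basis element is $1$ at every point. Hence $\|\phi\|=(|W|/|\Sigma|)^N$. So $\Theta_R$ lies in $U^\an$ and is the preimage of the set $\|\cdot\|\leq R^N$. These sets are compact, and they are cofinal among the compact subsets of $\mathbb E^\an$. Excision and the comparison theorems now give
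\[
\varinjlim_RH^j_{\Theta_R}(V,\Lambda)=H^j_c(\mathbb E^\an,R\phi^\an_*\Lambda)=H^j_c(\mathbb E_\Omega,R\phi_*\Lambda).
\]

Since $U$ is smooth of pure dimension $r$, the last group is dual to $H^{2r-j}(\mathbb E_\Omega,R\phi_!\Lambda(r))$. Since $\phi$ is quasi-finite, $R\phi_!\Lambda$ is a single sheaf, supported on a closed set of dimension $r$. The projective scheme $P_\Omega$ is covered by $r-s+1$ affine open sets, and so $\mathbb E_\Omega$ is too. By Artin's theorem and the \v{C}ech spectral sequence, the sheaf has no cohomology above degree $r+(r-s)$. As $2r-j>2r-s$, the group vanishes.

(b) By Serre duality, the group is dual to $H^{r-j}(Y,\omega_Y\otimes\mathcal N^N)$. For large $N$ the higher direct images under $f$ vanish, so this is the cohomology of a coherent sheaf on $P$. It vanishes because $r-j>\dim P$.
\end{proof}

\section{The general approach}\label{sec:approach}

Keep the notation of Section~\ref{subsec:cyclic}, with $\deg\km\leq n$. Fix $\kappa\in\Lambda$, and put
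\[
E_e:=\{z\in C(\F_{q^e})\setminus\km:\Fr_e(z)\neq\kappa\}.
\]

\begin{theorem}\label{thm:general}
Let $r\geq3$, $a\geq1$, and $h\geq\max\{1,2g\}$ be integers with
\begin{equation}\label{eqn:positivity}
r^r(2q)^{r-1}h+2g^2<q^a/2,
\end{equation}
and put $\rho=h+1-g$. Then $\#E_e\geq\rho^r-rn\rho$ for some $e$ with $ra\leq e<ra+r$.
\end{theorem}

In this section and the next we assume that the conclusion fails, and we derive a contradiction.

\subsection{The auxiliary divisors}

Let $ra\leq e<ra+r$. Put $a_i=a$ for $i<r$, and put $a_r=e-(r-1)a\geq a$. Let $\Gamma_i=\Gamma_i^e\subset C^r$ be the divisor $u_{i+1}=F^{a_i}u_i$. The first projection identifies $Z_e:=\bigcap_i\Gamma_i$ with the fixed scheme of $F^e$, which is finite and reduced. Define
\[
B_i:=\mathrm{pr}_{i+1}^{-1}(\km)\cap\bigcap_{j\neq i-1,\,i}\Gamma_j.
\]
On $B_i$ the coordinate $u_i$ is free, and $u_{i+2},\dots,u_{i-1}$ are determined by $u_{i+1}$. Thus $B_i\cong\km\times C$.

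\begin{lemma}\label{lem:auxiliary}
There is an effective divisor $W^e$ on $C^r$, whose line bundle is the $r$-th exterior tensor power of a line bundle $\mathcal H$ of degree $h$, with the following properties.
\begin{enumerate}[(a)]
\item $W^e$ contains each $B_i$ as a subscheme.
\item Let $y$ be a geometric point of $X^r$ whose image is not on $W^e$. If $F^{a_i}y_i=\sigma_iy_{i+1}$ for all $i$, with $\sigma_i\in\Lambda$, then $\sum_i\sigma_i=\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
A curve over a finite field has line bundles of every degree, and $h^0(\mathcal H)=\rho$ by Riemann--Roch. So $\mathcal H^{\boxtimes r}$ has a space of sections of dimension $\rho^r$. Vanishing on $B_i$ imposes at most $n\rho$ linear conditions. The set $E_e$ is Galois stable, so it defines a subscheme of $Z_e$ of length $\#E_e$. By assumption $rn\rho+\#E_e<\rho^r$. Hence some nonzero section vanishes on all these subschemes, and we let $W^e$ be its divisor.

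In (b), the image of $y$ lies in $Z_e$ but in neither $B_r$ nor $E_e$. So $z=\pi(y_1)$ is outside $\km$, and $\Fr_e(z)=\kappa$. The equations give $F^ey_1=(\sum_i\sigma_i)y_1$.
\end{proof}

\subsection{A family of Frobenius twists}

Let $M$ be a large integer, to be chosen in Lemma~\ref{lem:test}, and put
\[
e^*=M+ra+r-1.
\]
For $m\in\Z_{\geq0}^r$ write $|m|=\sum_im_i$. Call $m$ a \emph{vertex} if $M\leq|m|\leq M+r-1$. In that case $e(m):=e^*-|m|$ lies in $[ra,ra+r)$.

Put $Y=X^r$. For a vertex $m$, put $s_i=s_i(m)=\sum_{j<i}(a+m_j)$ for $1\leq i\leq r$, and define a finite flat morphism
\[
\psi_m\colon Y\to C^r,\qquad\psi_m(y)=(\pi F^{s_1}y_1,\dots,\pi F^{s_r}y_r).
\]
Set $W_m=\psi_m^*W^{e(m)}$ and $\Gamma_{i,m}=\psi_m^*\Gamma_i^{e(m)}$. Then $\Gamma_{i,m}$ is the pullback of $\Delta_C$ under $(\pi\times\pi)\circ\lambda_{i,m}$, where
\begin{equation}\label{eqn:lambda}
\lambda_{i,m}(y):=(F^{s_i+a_i}y_i,F^{s_{i+1}}y_{i+1})=
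\begin{cases}
(F^{s_{i+1}-m_i}y_i,\;F^{s_{i+1}}y_{i+1})&\text{if }i<r,\\
(F^{e^*-m_r}y_r,\;y_1)&\text{if }i=r.
\end{cases}
\end{equation}
Suppose that $m'\geq m$ coordinatewise and $m'_i=m_i$. Then \eqref{eqn:lambda} shows that, for some $c\geq0$,
\begin{equation}\label{eqn:twist}
\lambda_{i,m'}=(F\times F)^c\circ\lambda_{i,m}\qquad\text{and}\qquad\Gamma_{i,m'}=q^c\,\Gamma_{i,m}.
\end{equation}

For $m\in\Z_{\geq0}^r$ and $J\subseteq[r]$, define the cube
\[
[m;J]:=\prod_{i\in J}\{m_i\}\times\prod_{i\notin J}\{m_i,m_i+1\}.
\]
It has dimension $r-\#J$. Call it \emph{admissible} if all its points are vertices, which forces $J\neq\emptyset$. For an admissible cube $\beta=[m;J]$, put
\[
W_\beta=\sum_{m'\in\beta}W_{m'},\qquad\Gamma_{i,\beta}=\Gamma_{i,m}\quad(i\in J),\qquad\Sigma_\beta=\sum_{i\in J}\Gamma_{i,\beta}.
\]
If $\beta'$ is a face of $\beta$, then by \eqref{eqn:twist}
\begin{equation}\label{eqn:faces}
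W_{\beta'}\leq W_\beta\qquad\text{and}\qquad\Gamma_{i,\beta'}\geq\Gamma_{i,\beta}\quad(i\in J).
\end{equation}

The cube $\beta$ has at most $2^{r-1}$ points $m'$, and each satisfies $0\leq s_i(m')-s_i(m)\leq r-1$. So $W_\beta$ is the pullback under $\psi_m$ of a divisor as in Lemma~\ref{lem:ample}, with $w=(2q)^{r-1}h$. The map $\psi_m$ is a product of finite maps. Lemma~\ref{lem:ample} and \eqref{eqn:positivity} therefore show that
\begin{equation}\label{eqn:ample}
\Sigma_\beta-cW_\beta\text{ is ample relative to }Y\to X^{[r]\setminus J}\qquad(1\leq c\leq r^r).
\end{equation}

\begin{lemma}\label{lem:test}
We may choose $M\geq1$ and a point $x\in X(\overline\F_q)$ above some $z\in E_{e^*}$ so that $\mathbf x:=(x,\dots,x)$ lies on none of the divisors $W_m$.
\end{lemma}

\begin{proof}
There are infinitely many $e^*$ with $\#E_{e^*}\gg q^{e^*}$. If $K/k$ is geometric, this follows from the Chebotarev density theorem. If $K/k$ is a constant field extension, it holds because $\Fr_{e^*}(z)$ is $e^*$ times a fixed generator of $\Lambda$.

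Fix a vertex $m$. We count the $z\in C(\F_{q^{e^*}})$ for which $(F^{s_1}z,\dots,F^{s_r}z)\in W^{e(m)}$. The cyclic gaps between $s_1,\dots,s_r$ in $\Z/e^*\Z$ are $a_i+m_i\geq a$, and the largest gap is at least $e^*/r$. Substitute $z'=F^{s_j}z$, where $s_j$ comes just after the largest gap. Our point becomes $(F^{\tau_1}z',\dots,F^{\tau_r}z')$, where $0\leq\tau_i\leq e^*(1-1/r)$ and the $\tau_i$ differ pairwise by at least $a$.

The section defining $W^{e(m)}$ has nonzero pullback under $z'\mapsto(F^{\tau_i}z')_i$. To see this, fix $z_0\in C(\overline\F_q)$. For each $i$, choose a basis of the sections of $\mathcal H$ over $\overline\F_q$ with distinct vanishing orders $o_i\in[0,h]$ at $F^{\tau_i}z_0$. The pullbacks of the products of basis elements vanish at $z_0$ to the orders $\sum_io_iq^{\tau_i}$. These orders are distinct because $h<q^a$, so the pullbacks are linearly independent.

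Hence $m$ excludes at most $rhq^{e^*(1-1/r)}$ points $z$. There are at most $(e^*+1)^r$ vertices, so the total number of excluded points is $o(q^{e^*})$.
\end{proof}

We fix such $M$ and $\mathbf x$. By \eqref{eqn:lambda}, if $m_i=0$ then $\mathbf x\in\Gamma_{i,m}$. In that case the two coordinates of $\lambda_{i,m}(\mathbf x)$ differ by the following element of $\Lambda$:
\begin{equation}\label{eqn:values}
0\quad\text{if }i<r,\qquad\Fr_{e^*}(z)\quad\text{if }i=r.
\end{equation}

\subsection{Systems of cocycles}\label{subsec:systems}

For $i\notin I\subseteq[r]$, define the sign
\[
\sg(i,I):=(-1)^{\#\{j<i\,:\,j\notin I\}}.
\]
For distinct $i,j\notin I$ we have
\begin{equation}\label{eqn:signs}
\sg(i,I)\,\sg(j,I\cup\{i\})=-\sg(j,I)\,\sg(i,I\cup\{j\}).
\end{equation}

By a \emph{system} over a field $\F$ we mean the following data. For each admissible cube $\beta=[m;J]$, each $I\subseteq J$, and each level $b\in\{0,\dots,r\}$, there is a complex $A_b(\beta,I)$ of $\F$-vector spaces in non-negative degrees. There are also restriction maps of complexes, compatible with composition,
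\[
A_{b'}(\beta',I')\to A_b(\beta,I)\qquad(\beta'\text{ a face of }\beta,\ I'\subseteq I,\ b'\leq b).
\]
Given a system, form the total complex
\[
\cK_b(\beta):=\bigoplus_{I\subseteq J}A_b(\beta,I)[-\#I].
\]
On the $I$-component, its differential $d$ is $(-1)^{\#I}$ times the differential of $A_b(\beta,I)$, plus the restrictions to the components $I\cup\{i\}$ with signs $\sg(i,I)$. Up to the signs of the components, this is the usual alternating \v{C}ech complex. If $\beta'$ is a face of $\beta$ and $b'\leq b$, we obtain a map of complexes $\cK_{b'}(\beta')\to\cK_b(\beta)$ by discarding the components with $I\not\subseteq J$ and restricting the others.

Say that $\beta=[m;J]$ \emph{lies in the wall $I$} if $I\subseteq J$ and $m_i=0$ for all $i\in I$. Write $\one_i$ for the $i$-th unit vector.

\begin{proposition}\label{prop:system}
There is a system over a field $\F\supseteq\Lambda$ with the following properties.
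\begin{enumerate}[(i)]
\item For $\beta=[m;J]$, $j<\#J$, and $b<r$, the map $H^j(\cK_b(\beta))\to H^j(\cK_{b+1}(\beta))$ is zero.
\item For each vertex $m$ there is a cocycle $c_m\in\cK_0^{r-1}(m)$. On each admissible edge, the cocycles of the two endpoints have the same restriction.
\item Whenever $\beta$ lies in the wall $I$, there are linear maps $A_b^0(\beta,I)\to\F$, and these commute with restriction. If $\ev_I\colon\cK_b^{\#I}(\beta)\to\F$ denotes the resulting map on the $I$-component, then
\[
\sum_{i=1}^r\ev_{[r]\setminus\{i\}}(c_{M\one_i})=\Fr_{e^*}(z)-\kappa.
\]
\end{enumerate}
\end{proposition}

We prove this proposition in Section~\ref{sec:cocycle}.

\subsection{Proof of Theorem~\ref{thm:general}}

Use the cubical boundary operator
\[
\partial[m;J]=\sum_{i\notin J}\sg(i,J)\big([m+\one_i;J\cup\{i\}]-[m;J\cup\{i\}]\big).
\]
It satisfies $\partial^2=0$ by \eqref{eqn:signs}.

We first construct, for each admissible cube $\beta$ of dimension $j$, an element $v(\beta)\in\cK_{j+1}^{r-2-j}(\beta)$ such that
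\begin{equation}\label{eqn:v}
dv(m)=c_m\quad(j=0),\qquad dv(\beta)=v(\partial\beta)\quad(j\geq1).
\end{equation}
Here $v$ is extended linearly, and restriction maps are understood. For $j=0$, property (i) provides $v(m)$. Let $j\geq1$, and suppose that $v$ is defined on cubes of smaller dimension. Then $v(\partial\beta)\in\cK_j^{r-1-j}(\beta)$ is a cocycle: this follows from (ii) if $j=1$, and from $\partial^2=0$ if $j\geq2$. Its degree is $\#J-1$, so (i) provides $v(\beta)$.

Next we build chains that stretch between the vertices $M\one_i$. In the following sums, $m$ runs over the elements of $\Z_{\geq0}^r$ with $m_j=0$ for all $j\in I$. Put
\[
\nu_I=\sum_{|m|<M}[m;I],\qquad
\mu_I=\sum_{|m|=M-1}\ \sum_{i\notin I}\sg(i,I)\,[m+\one_i;I\cup\{i\}].
\]
For $I\neq[r]$, the cubes in $\mu_I$ are admissible, have dimension $r-1-\#I$, and lie in the wall $I$. The chain $\mu_{[r]\setminus\{i\}}$ is the single vertex $M\one_i$. Telescoping in each direction gives
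\[
\partial\nu_I=\mu_I-\sum_{i\notin I}\sg(i,I)\,\nu_{I\cup\{i\}}.
\]
Applying $\partial$ and using \eqref{eqn:signs}, we obtain
\begin{equation}\label{eqn:mu}
\partial\mu_I=\sum_{i\notin I}\sg(i,I)\,\mu_{I\cup\{i\}}\qquad(\#I\leq r-2).
\end{equation}

For $0\leq j\leq r-1$, define
\[
\Xi_j:=\sum_{\#I=j}\ev_I\big(dv(\mu_I)\big),
\]
where the evaluation is carried out cube by cube. If $\beta$ occurs in $\mu_I$, then $v(\beta)$ has degree $\#I-1$. In particular $\Xi_0=0$. Moreover, the $I$-component of $v(\beta)$ is zero, because it would have negative degree. Since evaluation commutes with restriction, it follows that
\[
\ev_I(dv(\beta))=\sum_{i\in I}\sg(i,I\setminus\{i\})\,\ev_{I\setminus\{i\}}(v(\beta)).
\]
For $j\geq1$ we combine this with \eqref{eqn:mu} and \eqref{eqn:v} to find
\[
\Xi_j=\sum_{\#I=j-1}\ \sum_{i\notin I}\sg(i,I)\,\ev_I\big(v(\mu_{I\cup\{i\}})\big)
=\sum_{\#I=j-1}\ev_I\big(v(\partial\mu_I)\big)=\Xi_{j-1}.
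\]
Hence $\Xi_{r-1}=0$. But $\Xi_{r-1}=\Fr_{e^*}(z)-\kappa$ by \eqref{eqn:v} and (iii), and this is nonzero because $z\in E_{e^*}$. This contradiction proves the theorem. \qed

\section{The fundamental cocycle}\label{sec:cocycle}

We now prove Proposition~\ref{prop:system}. Put $I_i:=[r]\setminus\{i-1\}$, with indices modulo $r$. Note that $i\in I_i$.

In both cases below we construct degree zero cocycles $\sigma_{i,m}\in A_0^0(m,I_i)$. They record the element of $\Lambda$ by which the two coordinates of $\lambda_{i,m}$ differ. We take the $I_i$-component of $c_m$ to be $\sigma_{i,m}$ for $i\neq1$, and $\sigma_{1,m}-\kappa$ for $i=1$. All other components of $c_m$ are zero. Since $\sg(i-1,I_i)=1$, property (ii) amounts to two statements:
\begin{enumerate}[(A)]
\item We have $\sum_i\sigma_{i,m}=\kappa$ in $A_0^0(m,[r])$.
\item If $\beta$ is an admissible edge joining $m$ to $m'=m+\one_{i-1}$, then $\sigma_{i,m}=\sigma_{i,m'}$ in $A_0^0(\beta,I_i)$.
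\end{enumerate}
The maps in (iii) will be given by evaluation at $\mathbf x$, so the formula in (iii) will follow from \eqref{eqn:values}.

\subsection{Tame covers}

Suppose that $\ell\neq p$, and take $\F=\Lambda$. Fix an injective resolution $\Lambda\to\mathcal I^\bullet$ by sheaves of $\Lambda$-vector spaces on the \'etale site of $Y^\an$. For $0<\delta\leq1$, define the open tube
\[
T_{b,\delta}(\beta,I):=\big\{y\in(Y\setminus W_\beta)^\an:|\Gamma_{i,\beta}|(y)<\delta\,|W_\beta|(y)^{r^b}\text{ for all }i\in I\big\},
\]
and put
\[
A_b(\beta,I):=\varinjlim_{\delta\to0}\mathcal I^\bullet\big(T_{b,\delta}(\beta,I)\big).
\]
The tubes shrink as $I$ and $b$ grow. By \eqref{eqn:faces}, they also shrink as $\beta$ grows. So these complexes form a system.

\smallskip
\emph{Property (i).} Put $V=(Y\setminus W_\beta)^\an$, and let
\[
\Theta_{b,\delta}:=V\setminus\bigcup_{i\in J}T_{b,\delta}(\beta,\{i\}).
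\]
Injective sheaves are flasque on open subsets. Hence, for fixed $\delta$, the total complex is quasi-isomorphic to its subcomplex of sections of $\mathcal I^\bullet$ over $V$ with support in $\Theta_{b,\delta}$. It follows that
\[
H^j(\cK_b(\beta))=\varinjlim_{\delta\to0}H^j_{\Theta_{b,\delta}}(V,\Lambda).
\]

Let $\Theta_R$ be the set in Lemma~\ref{lem:vanishing}(a) for the divisors $\Sigma_\beta$ and $r^{b+1}W_\beta$. On $\Theta_{b,\delta}$ we have $|\Sigma_\beta|\geq\delta^r|W_\beta|^{r^{b+1}}$. Also $|\Gamma_{i,\beta}|\geq|\Sigma_\beta|$ everywhere. Therefore
\[
\Theta_{b,\delta}\subseteq\Theta_R\subseteq\Theta_{b+1,1/R}\qquad(R\geq\delta^{-r}).
\]
The map in (i) thus factors through $\varinjlim_RH^j_{\Theta_R}(V,\Lambda)$. This group vanishes for $j<\#J$ by \eqref{eqn:ample} and Lemma~\ref{lem:vanishing}(a).

\smallskip
\emph{Property (ii).} Fix a vertex $m$, and write $W=W^{e(m)}$. Let $y\in T_{0,1}(m,I_i)$, and put $u=\psi_m(y)$. Then $|\Gamma_j|(u)<|W|(u)$ for all $j\neq i-1$. Lemma~\ref{lem:auxiliary}(a) gives
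\[
|W|(u)\leq|B_i|(u)=\max\Big\{|\km|(u_{i+1}),\ \max_{j\neq i-1,\,i}|\Gamma_j|(u)\Big\}.
\]
The maximum on the right must be attained by the first entry. Consequently
\[
|\Gamma_i|(u)<|W|(u)\leq|\km|(u_{i+1}),
\]
which says that $\lambda_{i,m}(y)\in\mathcal G$. By Lemma~\ref{lem:twist}, we may define the locally constant function $\sigma_{i,m}:=\sigma\circ\lambda_{i,m}$ on $T_{0,1}(m,I_i)$. Statement (B) follows from \eqref{eqn:twist} and the invariance of $\sigma$ under $F\times F$.

For (A), let $y\in T_{0,1}(m,[r])$. Then $|\Gamma_j|(u)<|W|(u)\leq1$ for every $j$, so $\bar u\in Z_{e(m)}$. Suppose that $\bar u\in W$. Since $Z_{e(m)}$ is finite and reduced, it is then contained in $W$ near $\bar u$. This gives $|W|(u)\leq\max_j|\Gamma_j|(u)$, which is false. So $\bar u\notin W$. By the definition of $\sigma$, the reduction $y'$ of $(F^{s_i}y_i)_i$ satisfies
\[
F^{a_i}y'_i=\sigma_{i,m}(y)\,y'_{i+1}\qquad\text{for all }i.
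\]
Now Lemma~\ref{lem:auxiliary}(b) gives (A).

\smallskip
\emph{Property (iii).} Regard $\mathbf x$ as a point of $Y(\Omega)$. If $\beta$ lies in the wall $I$, then $|W_\beta|(\mathbf x)=1$ and $|\Gamma_{i,\beta}|(\mathbf x)=0$ for $i\in I$. So $\mathbf x$ lies in every tube $T_{b,\delta}(\beta,I)$. Fix a linear retraction of the stalk $\mathcal I^0_{\mathbf x}$ onto its subspace $\Lambda$. Taking the germ at $\mathbf x$ and applying this retraction gives maps that commute with restriction. They send a locally constant function to its value at $\mathbf x$, as required.

\subsection{Wild covers}

Suppose that $\ell=p$. Take $\F=\overline\F_q$, and extend scalars to $\F$. There are finitely many admissible cubes. By \eqref{eqn:ample} and Lemma~\ref{lem:vanishing}(b), we may therefore fix a power $N$ of $p$ such that
\begin{equation}\label{eqn:coherent}
H^j\big(Y,\cO(2NW_\beta-N\Sigma_\beta)\big)=0\qquad(j<\#J)
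\end{equation}
for every admissible $\beta=[m;J]$. Put
\[
Y_{\beta,I}:=\bigcap_{i\in I}N\Gamma_{i,\beta},
\]
the scheme-theoretic intersection, with $Y_{\beta,\emptyset}=Y$. Fix a finite affine open cover of $Y$. For every level $b$, let $A_b(\beta,I)$ be the \v{C}ech complex of $\cO(2NW_\beta)|_{Y_{\beta,I}}$ for this cover. By \eqref{eqn:faces}, these complexes form a system.

\smallskip
\emph{Property (i).} Every subfamily of the $\Gamma_{i,\beta}$ meets in the expected codimension, so their local equations form a regular sequence. The tensor product over $i\in J$ of the complexes $[\cO_Y\to\cO_{N\Gamma_{i,\beta}}]$ is therefore a resolution of $\cO(-N\Sigma_\beta)$. Hence $H^j(\cK_b(\beta))$ is the group in \eqref{eqn:coherent}, and it vanishes.

\smallskip
\emph{Property (ii).} Fix $m$ and $i$, and again write $u=\psi_m(y)$. The scheme $D=Y_{m,I_i}$ is a complete intersection curve, so it has no embedded points. Let $D^\circ$ be the dense open subset on which $u_{i+1}\notin\kf$. At each point of $D^\circ$, the first coordinate of $\lambda_{i,m}$ is the translate of the second by a unique element of $\Lambda=\F_p$. This defines a locally constant function $\sigma_{i,m}$, which we view as a section of $\cO_{D^\circ}$.

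Let $w$ be a local equation for $W_m$. We claim that $w^N\sigma_{i,m}$ extends regularly to $D$. Consider a point of $D$ at which $u_{i+1}$ lies over a ramified prime $\kp$, with conductor exponent $c$ and uniformizer $\varpi$. By Artin--Schreier theory \cite[Prop.~3.7.8]{Stichtenoth}, there is $\theta\in K$ with $\theta(\sigma y)=\theta(y)+\sigma$ whose pole above $\kp$ has order $c-1$. Then $\varpi^c\theta$ is regular above $\kp$. On $X\times_CX$, the function
\[
(\varpi^c\theta)(y)-(\varpi^c\theta)(y')
\]
is therefore regular above $\kp$. On the nearby unramified points with $y=\sigma y'$, it equals $\varpi^c\sigma$.

Now let $D_1=\bigcap_{j\in I_i}\Gamma_{j,m}$. The map $\lambda_{i,m}$ sends this scheme into $X\times_CX$. By Lemma~\ref{lem:auxiliary}(a), the restriction of $w$ to $D_1$ is a multiple of $\varpi^c(u_{i+1})$. So $w\sigma_{i,m}$ agrees on $D_1\cap D^\circ$ with a function $\varphi$ that is regular on $Y$ near our point. Since $N$ is a power of $p$ and $\sigma_{i,m}$ takes values in $\F_p$, the function
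\[
(w\sigma_{i,m}-\varphi)^N=w^N\sigma_{i,m}-\varphi^N
\]
vanishes on the scheme $D^\circ$ near our point. This proves the claim.

Thus $\sigma_{i,m}$ extends uniquely to a section of $\cO(2NW_m)|_D$. In the local trivialization given by $w$, this section is $w^N$ times a regular function.

For (B), the two sections agree on a dense open subset of $Y_{\beta,I_i}$ by \eqref{eqn:twist}. They agree everywhere because this curve has no embedded points. For (A), consider a point of the finite scheme $Y_{m,[r]}$. If it is not on $W_m$, then the $\sigma_{i,m}$ are constant near it, and Lemma~\ref{lem:auxiliary}(b) applies. Suppose that it is on $W_m$. Since $Z_{e(m)}$ is reduced, $w$ lies in the ideal generated by the local equations of the $\Gamma_{j,m}$. So $w^N$ vanishes on $Y_{m,[r]}$ near this point, and every term in (A) vanishes there.

\smallskip
\emph{Property (iii).} Fix one member of the affine cover that contains $\mathbf x$. If $\beta$ lies in the wall $I$, then $\mathbf x\in Y_{\beta,I}\setminus W_\beta$. Take the component of a \v{C}ech $0$-cochain on the chosen open set, and evaluate it at $\mathbf x$ using the canonical trivialization of $\cO(2NW_\beta)$ away from $W_\beta$. These maps commute with restriction, and they send $\sigma_{i,m}$ to its value at $\mathbf x$.

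This completes the proof of Proposition~\ref{prop:system}, and hence of Theorem~\ref{thm:general}. \qed

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
The coset $S$ is contained in a coset of a subgroup of prime index. Replacing $K$ by the fixed field of that subgroup, we may assume that $K/k$ has prime degree and $S=\{\kappa\}$.

Put $U=q^a/(2qr)^r$ and $h=\lfloor U\rfloor$. By \eqref{eqn:hyp},
\[
U\geq8\max\{(g+1)^2,n^{1/(r-1)}\}.
\]
Hence $h\geq\max\{1,2g\}$. We also have $r^r(2q)^{r-1}h\leq q^a/4$ and $2g^2<q^a/4$, so \eqref{eqn:positivity} holds. Moreover $\rho\geq U/2\geq4n^{1/(r-1)}$, which gives $\rho^{r-1}\geq2rn$. Theorem~\ref{thm:general} thus provides $e\in[ra,ra+r)$ with
\[
\#E_e\geq\tfrac12\rho^r\geq(U/4)^r.
\]

The number of points of $C(\F_{q^e})$ defined over a proper subfield is at most
\[
\sum_{j\leq e/2}2(g+1)q^j\leq4(g+1)q^{e/2}.
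\]
By \eqref{eqn:hyp} we have $U/4\geq2(g+1)q^{(a+1)/2}$, and so $(U/4)^r\geq8(g+1)q^{e/2}$. At least half of the points of $E_e$ therefore have degree exactly $e$. They lie over at least
\[
\frac{(U/8)^r}{e}\geq(4qr)^{-r^2}\frac{q^{ra}}{e}
\]
primes of degree $e$, and each of these primes has $\Frob_\kp\neq\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Take $r=3+\lfloor(\log n/\log\log n)^{1/3}\rfloor$, and let $a$ be the least integer satisfying \eqref{eqn:hyp}. Theorem~\ref{thm:explicit} gives a suitable prime of degree less than
\[
r(a+1)\leq\log_qn+\frac{\log_qn}{r-1}+O\big(r^2\log r+r\log(g+1)\big).
\]
Both $(\log_qn)/(r-1)$ and $r^2\log r$ are $O(R(n))$, and $r\ll(\log n)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proportion}]
Fix $r\geq3$ with $r/(r-1)<1+\epsilon$, and put $a=\lfloor(d+1)/r\rfloor-1$. Then $d-2r\leq ra$ and $ra+r-1\leq d$. We have
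\[
q^a\geq q^{d/r-2}\qquad\text{and}\qquad n^{1/(r-1)}\leq q^{d/((1+\epsilon)(r-1))}.
\]
So \eqref{eqn:hyp} holds once $d$ is large in terms of $q$, $g$, and $\epsilon$. Theorem~\ref{thm:explicit} gives the result with $c=(4qr)^{-r^2}q^{-2r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
The cyclotomic function field attached to $Q$ is an abelian extension of $\F_q(t)$ with group $(\F_q[t]/Q)^\times$. Its conductor divides $\km=(Q)_0+\infty$, where $(Q)_0$ is the divisor of zeros of $Q$. The Frobenius of a monic irreducible $P\nmid Q$ is $P\bmod Q$; see \cite[Ch.~12]{Rosen}. Apply Theorem~\ref{thm:abelian} with $S=\ker\chi$ and with $n+1$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (a), every proper subgroup lies in the kernel of a nonprincipal character, so Theorem~\ref{thm:dirichlet} applies.

For (b), let $\mathcal D$ be the discriminant. The cycle type at $P\nmid\mathcal D$ is even exactly when $P$ splits in $\F_q(t)(\sqrt{\mathcal D})$. Apply Theorem~\ref{thm:abelian} to this extension with $\km=(\mathcal D)_0+\infty$, once for each of the two singletons $S$.

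For (c), the curve is a separable double cover of $\mathbb P^1$. By the Riemann--Hurwitz formula, its conductor has degree at most $2n+2$. Theorem~\ref{thm:abelian} provides a split prime of degree at most $d$, and the closed points above it have the same degree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
The polynomial $\Pi=\prod_{j=1}^d(t^{q^j}-t)$ has degree less than $2q^d$, and it is divisible by every irreducible of degree at most $d$. Let $f$ be whichever of $\Pi$ and $t\Pi$ has odd degree. Take the extension $y^2=1+f$ if $q$ is odd, and $y^2+y=f$ if $q$ is even. It is ramified at infinity, and its conductor has degree at most $\deg f+1\leq2q^d+1$. Every finite prime of degree at most $d$ divides $f$, and therefore splits.
\end{proof}

\end{document}
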